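\documentclass{article}
\usepackage{latexsym,amsmath,amssymb}
\newenvironment{proof}{\par\medskip\noindent{\em Proof:}}{\hfill$\Box$\par\medskip}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Trw}{\operatorname{Tr}_w}
\newcommand{\Det}{\operatorname{Det}}
\newcommand{\detr}{\operatorname{det}_3}
\newcommand{\D}{\mathcal{D}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\dsl}{\partial\!\!\!/}
\newcommand{\jp}{\langle\partial\rangle}
\newcommand{\wick}[1]{{:}#1{:}}

\begin{document}

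\title{A Rigorous Path Integral for $\mathcal N=(2,2)$ Supersymmetric Gauge Theory on a Torus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The gauged linear sigma model for $\CC P^{N-1}$, a supersymmetric $U(1)$ gauge theory with $N$ charged multiplets, is constructed on any flat two-torus at every value of the coupling. The path integral is defined as the limit of finite-dimensional integrals over the Fourier modes of the gauge multiplet. The limit exists in every instanton sector, with no counterterm beyond the one for the Fayet-Iliopoulos parameter, and the sum over sectors converges absolutely. Supersymmetric localization is shown to be exact for this path integral. It gives the Witten index $N$ and the quantum cohomology relation $\sigma^N=q$.
\end{abstract}

\section*{Introduction}
\subsection*{Motivation}
A path integral proof of an index theorem makes two claims: the integral exists, and steepest descent computes it. Fine and Sawin proved both for supersymmetric quantum mechanics, obtaining the Gauss-Bonnet-Chern theorem \cite{FS12} and later the index theorem for twisted Dirac operators \cite{FS16}. The first of these papers ends with the hope that the same can be done for cohomological field theories.

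The most consequential of those theories are gauge theories that count instantons. Their predictions are normally proved by replacing the path integral with an integral over a moduli space, which leaves open whether the path integral exists. The basic example is Witten's gauged linear sigma model for $\CC P^{N-1}$ \cite{Witten93}. It has a $U(1)$ gauge field, a neutral complex scalar $\sigma$, $N$ charged scalars with a quartic potential, and fermions with gauge and Yukawa couplings. Its instantons are vortices. On a torus, with weight $q$ per unit of instanton number, the prediction is
\[
\langle\sigma(x_1)\cdots\sigma(x_n)\rangle=\sum_{z^N=q}z^n .
\]
The case $n=0$ is the Euler characteristic of $\CC P^{N-1}$. In general the right side is the trace of a power of the hyperplane class on quantum cohomology. This paper constructs the theory and proves the formula.

\subsection*{Related results}
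The formula originates with Witten \cite{Witten93} and Morrison and Plesser \cite{MP95}. Bertram, Daskalopoulos and Wentworth \cite{BDW96} computed the corresponding intersection numbers on moduli spaces. Physical derivations by localization are in \cite{CCP15,BZ16}, following \cite{BEHT14}. The treatment of the constant modes in Section~\ref{sc:qc}, including the shifted contour, is taken from those papers.

On the constructive side, Jaffe, Lesniewski and Weitsman \cite{JLW87,JL88} built the $\mathcal N=2$ Wess-Zumino model on a cylinder and computed its index, and Jaffe \cite{Jaffe01} studied its elliptic genus. That model has no gauge field. Brydges, Fr\"ohlich and Seiler \cite{BFS} constructed the abelian Higgs model, with the diamagnetic inequality as a central tool. Barashkov, Chandra, Chevyrev, Koller and Mohamed \cite{BCCKM26} construct it using the covariant Gaussian field as reference measure, a choice also made here. Bringmann, Cao, Hairer and Zhao \cite{BCHZ26} construct the non-abelian Higgs measure on the torus. These Higgs models have no fermions. The use of regularized determinants for Yukawa couplings follows Seiler \cite{Seiler75}, and the stability argument adapts Nelson's \cite{Nelson66}.

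The present construction appears to be the first for a supersymmetric gauge theory with charged matter in more than one dimension.

\subsection*{Technical Introduction}
The matter fields are Gaussian once the gauge multiplet is given, so they can be integrated exactly. Keeping only the modes $|p|\le\Lambda$ of the gauge multiplet then leaves the finite-dimensional integral of Eq.~\eqref{eq:def}, which is exactly supersymmetric. The principal result is Theorem~\ref{th:main}: as $\Lambda\to\infty$, the measure on the bosonic fields and all correlation functions converge, whether or not they are topological. Theorem~\ref{th:qc} evaluates the topological ones.

There are three obstacles. First, the usual bounds on a Yukawa determinant lose a factor $\exp(C\log\Lambda\int(|A|^2+|\sigma|^2))$, and the action has no potential for $A$ or $\sigma$ to absorb it. Proposition~\ref{pr:dom} instead bounds the fermion determinant by the boson determinant in the same background. Second, the scalar mass and the vacuum energy have divergent contributions, whose cancellation must be proved with bounds. This is Proposition~\ref{pr:U}. Third, the classical action does not confine the constant mode $M$ of $\sigma$. The integral over $M$ converges only through a quantum effect, a factor $\exp(-c\log^2|M|)$. Extracting this factor requires estimates that improve as $|M|$ grows.

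\subsection*{Outline}
Section 1 defines the approximate path integral. Section 2 collects operator estimates. Section 3 proves the determinant bound and shows that the approximate integral converges. Section 4 rewrites it as a Gaussian expectation, and Section 5 cancels the divergences. Section 6 removes the cutoff. Section 7 proves the localization formula.

\section{The Approximate Path Integral}
The fields and the action are those of \cite{Witten93}, in twisted notation. On a flat torus the twist is only a relabelling. The material on determinants is standard. The result needed later is Proposition~\ref{pr:Z}.

\subsection{The Fields}
Fix a flat two-torus, rescaled to have area one, an integer $N\ge1$, a coupling $g>0$ and a Fayet-Iliopoulos parameter $r\in\mathbb R$. Constants $C,c,\delta>0$ depend only on these data unless otherwise stated, and may change from line to line. Put $\partial=\partial_1-i\partial_2$ and $\bar\partial=\partial_1+i\partial_2$. For $p$ in the dual lattice let $e_p=e^{ip\cdot x}$ and $\hat p=i(p_1+ip_2)$, so $\bar\partial e_p=\hat pe_p$. Let $P_\kappa$ project onto the modes $|p|\le\kappa$.

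Let $L$ be a Hermitian line bundle of degree $k$, and put $F_0=2\pi k$. A unitary connection $\nabla$ with curvature $F=i[\nabla_1,\nabla_2]$ is determined by $B=\nabla_1+i\nabla_2$. This operator has index $k$, and
\[
B^*B=\nabla^*\nabla-F,\qquad BB^*=\nabla^*\nabla+F .
\]
Fix $B_L$ of constant curvature and write $B=B_L+\alpha$. Then $2F=2F_0+\partial\alpha+\bar\partial\bar\alpha$. In Coulomb gauge $\alpha=a+\bar\partial\Delta^{-1}(F-F_0)$. Here $a\in\CC$ lies in a bounded fundamental domain $\cJ$, of area $4\pi^2$, for the lattice $\{\hat p\}$.

The gauge multiplet consists of $\alpha$, a complex function $\sigma$, an auxiliary field $h$, and odd fields $\lambda,\bar\lambda,\eta,\chi$. The supersymmetry is the odd derivation
\[
Q\alpha=\lambda,\quad Q\bar\alpha=\bar\lambda,\quad Q\lambda=-\bar\partial\sigma,\quad Q\bar\lambda=\partial\sigma,\quad Q\bar\sigma=\eta,\quad Q\chi=h,
\]
with $Q\sigma=Q\eta=Qh=0$. Its square is a gauge transformation. Set
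\[
\beta=(\tfrac\eta2-\chi,\ \bar\lambda),\quad
\gamma=\begin{pmatrix}\frac\eta2+\chi\\-\lambda\end{pmatrix},\quad
\dsl=\begin{pmatrix}0&\partial\\ \bar\partial&0\end{pmatrix},\quad
\D=\begin{pmatrix}\bar\sigma&B^*\\-B&\sigma\end{pmatrix},
\]
and $H=B^*B+|\sigma|^2+h$. The action of the gauge multiplet is
\begin{align}
\cS&=\frac1{2g^2}\int\big(2hF-h^2+|\nabla\sigma|^2-\beta\dsl\gamma\big)-r\int h\nonumber\\
&=Q\Big(\frac1{2g^2}\int\big(\chi(2F-h)+\tfrac12\bar\sigma(\partial\lambda-\bar\partial\bar\lambda)\big)-r\int\chi\Big).\label{eq:action}
\end{align}
Each of the $N$ matter multiplets has a section $\phi$ of $L$ and a Dirac fermion $\Psi$, with action
\[
\int\big(\bar\phi H\phi+\bar\Psi\D\Psi+\bar\phi\beta\Psi+\bar\Psi\gamma\phi\big).
\]
The field $h$ is integrated over $h=F+iD+1$ with $D$ real. The constant $1$ is a shift of contour that keeps $H$ invertible. Formally, the $D$ integral produces the potential $\frac{g^2}2(|\phi|^2-r)^2$.

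\subsection{Determinants}
Write $\|\cdot\|_n$ for the Schatten norms. The determinant $\detr(1+K)$ is continuous in $\|\cdot\|_3$ and satisfies \cite{Simon05}
\begin{equation}
|\detr(1+K)|\le e^{C\|K\|_3^3},\qquad d\log\detr(1+K)=\Tr\big((1+K)^{-1}K^2\,dK\big).\label{eq:det3}
\end{equation}

For a classical pseudodifferential operator $X$, let $\Trw X$ be the constant term at $z=0$ of $\Tr(Xw^{-z})$. The weight is $w=1+\nabla^*\nabla$ for some unitary connection on $L$, and $w=1-\Delta$ on functions. By \cite{CDMP02}, $\Trw[X,Y]$ is a fixed multiple of $\operatorname{res}(X[Y,\log w])$. Likewise $\Trw X-\Tr_{w'}X$ is a fixed multiple of $\operatorname{res}(X(\log w-\log w'))$. The residue is the integral over the cosphere bundle of the trace of the symbol of order $-2$. Counting orders gives two rules.
\begin{itemize}
\item $\Trw XY=\Trw YX$ if the orders add to at most $-2$. The same holds if they add to $-1$ and one principal symbol is independent of $x$.
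\item For $X$ of order $-1$, the effect of changing $w$ depends only on the matrix trace of the symbol of order $-1$. For order $-2$ there is no effect.
\end{itemize}
For $K$ of order $-1$ define
\[
\ft(K)=\Trw K-\tfrac12\Trw K^2,\qquad \Det(1+K)=\detr(1+K)\,e^{\ft(K)} .
\]
By the first rule, $d\log\Det X=\Trw(X^{-1}dX)$. Hence $\Det$ is multiplicative. Adjoints conjugate it, and it is unchanged under conjugation by an invertible elliptic operator whose principal symbol is independent of $x$. For $K$ of order $-2$ it equals $\det_2(1+K)e^{\Trw K}$. So if $X>0$ is of Laplace type and $Y$ is self-adjoint of order $0$, then
\begin{equation}
|\Det(1+iX^{-1}Y)|\ge1,\qquad 0<\Det(1+X^{-1}Y)\le e^{\Trw X^{-1}Y},\label{eq:concave}
\end{equation}
where the second inequality assumes $X+Y>0$.

\subsection{The Matter Integral}
A \emph{constant background} has $\alpha=a$ and $\sigma=M_*\ne0$ constant, with $h$ and the odd fields zero. Write $B_0,\D_0$ for its operators, and put $\mu=|M_*|$,
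\[
G_0=(B_0^*B_0+\mu^2)^{-1},\qquad G_0'=(B_0B_0^*+\mu^2)^{-1},
\]
\[
S_0=\D_0^{-1}=\begin{pmatrix}M_*G_0&-B_0^*G_0'\\ B_0G_0&\bar M_*G_0'\end{pmatrix}.
\]
Note $B_0^*G_0'=G_0B_0^*$ and $\Tr(G_0-G_0')=k/\mu^2$. For smooth fields with $H$ invertible, define the integral over one matter multiplet to be
\begin{equation}
Z=M_*^{-k}\,\frac{\Det\big(S_0(\D-\gamma H^{-1}\beta)\big)}{\Det(G_0H)}
=M_*^{-k}\,\frac{\Det(S_0\D)}{\Det\big(G_0(H-\beta S\gamma)\big)}.\label{eq:Z}
\end{equation}
The second form holds on the dense set where $S=\D^{-1}$ exists.

\begin{proposition}\label{pr:Z}
$Z$ is independent of the weight and of the constant background. It is gauge invariant, and $QZ=0$.
\end{proposition}
\begin{proof}
Let $b$ be the principal symbol of $B$. In both numerator and denominator, the symbol of order $-1$ has trace $(\alpha-a)/b+(\bar\alpha-\bar a)/\bar b$. So the weight does not matter. At a constant background, the terms in $d\alpha$, $d\bar\alpha$ and $d\bar\sigma$ cancel by cyclicity, leaving
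\begin{equation}
d\log Z=\bar M_*\Trw\big((G_0'-G_0)\,d\sigma\big)-\Trw(G_0\,dh).\label{eq:first}
\end{equation}
Along constant backgrounds this is $-k\,dM_*/M_*$. With multiplicativity, this proves independence of the background.

A gauge transformation $u$ conjugates all the operators. By multiplicativity and independence of the weight, it multiplies $Z$ by a factor independent of the fields, and this factor is a character of $u$. The character has zero derivative by Eq.~\eqref{eq:first}. It is $1$ on $u=e_p$, which maps constant backgrounds to constant backgrounds. So it is trivial.

For the last claim put $\varepsilon=(1,0)^T$, $v_1=(\sigma,B)^T$ and $v_2=(\sigma,-B^*)$. Direct calculation gives
\[
Q\D=\gamma\varepsilon^*+\varepsilon\beta,\quad QH=\beta v_1+v_2\gamma,\quad Q\gamma=\varepsilon H-\D v_1,\quad Q\beta=v_2\D-H\varepsilon^* .
\]
Hence $\tilde H=H-\beta S\gamma$ satisfies $Q\tilde H=\tilde H\varepsilon^*S\gamma+\beta S\varepsilon\tilde H$. The principal symbols of $\tilde H$ and $S$ are independent of $x$, so
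\[
\Trw(\tilde H^{-1}Q\tilde H)=\Trw(\varepsilon^*S\gamma)+\Trw(\beta S\varepsilon)=\Trw(S\,Q\D).
\]
Thus $QZ=0$.
\end{proof}

\subsection{The Cutoff}
Restrict $F,\sigma,D,\beta,\gamma$ to the modes $|p|\le\Lambda$, for an integer $\Lambda$. Write $M$ and $D_0$ for the constant modes of $\sigma$ and $D$. The action splits as $\cS_0+\cS'$ between constant and nonconstant modes. Let $\EE'_g$ be the normalized Gaussian and Berezin integral with weight $e^{-\cS'}$. Its bosonic modes have variances
\[
\EE'_g|F_p|^2=\EE'_g|D_p|^2=g^2,\qquad \EE'_g|\sigma_p|^2=2g^2|p|^{-2}.
\]
For a polynomial $\OO$ in the modes of $F,\sigma,\bar\sigma,D,\beta,\gamma$, the \emph{approximate path integral} is
\begin{equation}
\langle\OO\rangle_{k,\Lambda}=\int_\CC\frac{d^2M}\pi\int_\cJ\frac{d^2a}\pi\int_{\mathbb R}\frac{dD_0}{2\pi}\oint e^{-\cS_0}\,\EE'_g\big[\OO Z^N\big].\label{eq:def}
\end{equation}
The $M$ integral is done last. The symbol $\oint$ takes the coefficient of $\beta_1\gamma_1\beta_2\gamma_2=\eta\chi\lambda\bar\lambda$ in the constant modes. On gauge-invariant functions $Q$ acts as a divergence-free vector field in these coordinates, with $QF=\frac12(\partial\lambda+\bar\partial\bar\lambda)$ and $QD=iQF$.

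\section{The Reference Operators and the Norm}
Lemma~\ref{lm:norm} consists of standard estimates, recorded with their dependence on $\mu$. Lemma~\ref{lm:loop} says that heavy matter decouples.

Given $k,a,M$, choose $M_*=M$ if $|M|\ge4+2\pi|k|$, and $M_*=4+2\pi|k|$ otherwise. Thus $|F_0|\le\mu\le\mu^2/4$. This choice makes the constants below independent of $k$, $a$ and $M$. Put $\Omega=G_0^{-1/2}$ on sections of $L$. On the gaugino fields put $\Omega=\jp=(1-\Delta)^{1/2}$.

Write $X=O(\Omega^j)$ if $\Omega^sX\Omega^{-s-j}$ is uniformly bounded for each $s$. Since $[B_0,B_0^*]=2F_0$, the operators $B_0,B_0^*,\mu,F_0$ are $O(\Omega)$, while $G_0'=O(\Omega^{-2})$ and $S_0=O(\Omega^{-1})$.

Take a partition of unity $\sum\theta_j^2=1$ subordinate to discs. Trivialize $L$ on each disc so that the constant curvature connection has a linear connection form. This form is $O(\mu)$. The isometry $\iota\phi=(\theta_j\phi)_j$ and its adjoint are therefore uniformly bounded between the Sobolev scales of $\Omega$ and of $\omega=(\mu^2-\Delta)^{1/2}$, for orders in $[-2,2]$. Define
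\[
\|f\|_\circ=\|\jp^{-1/10}f\|_{L^{20}}
\]
for functions, and $\|\phi\|_\circ=\|\iota\phi\|_\circ$ for sections. Let $\Pi_n$ be the spectral projection onto $\Omega\le n\mu$.

\begin{lemma}\label{lm:norm}
On sections of $L$ the following hold.
\begin{enumerate}
\item[(a)] $\|\Omega^{-s}\|_j\le C\mu^{2/j-s}$ for $sj>2$. Also $\operatorname{rank}\Pi_n\le C(n\mu)^2$ and $\Tr\Pi_n\Omega^{-2}\le C\log(n\mu)$.
\item[(b)] Let $0\le s,t\le2$ and $s+t>1$. If $u=0$ or $0<u<\min(s,t,s+t-1)$, then $\|\Omega^{-s}f\Omega^{-t}\|_2\le C\mu^{-\delta}\|f\|_{H^{-u}}$. For $s>1$, $\sum_p\|\Omega^{-s}e_p\phi\|^2\le C\|\phi\|_{L^2}^2$.
\item[(c)] $\|\Omega^{-1/10}f\Omega^{-1/10}\|\le C\|f\|_\circ$. This also holds when $f$ is a section, acting from functions to sections.
\item[(d)] $\Trw(G_0f)=\big(-\frac{\log\mu}{2\pi}+O(|k|\mu^{-2})\big)\int f+O(\mu^{-2}\|f\|_{H^{-2}})$, and likewise for $G_0'$.
\end{enumerate}
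\end{lemma}
\begin{proof}
In (a)--(c) use $\iota$ to replace $\Omega$ by $\omega$. Then (a) is a count of lattice points. Part (b) is the estimate $\sum_q\langle q\rangle^{-2s}\langle p+q\rangle^{-2t}\le C\langle p\rangle^{-2u}$, with a slightly smaller exponent used to gain $\mu^{-\delta}$. Part (c) follows by duality from the fractional Leibniz rule and the embedding $H^{1/10}\subset L^{20/9}$.

For (d) use the weight $\Omega^2$. By Mehler's formula, the diagonal of $e^{-t\Omega^2}$ is a sum over periods $x_0$ of
\[
\frac{F_0\,e^{(F_0-\mu^2)t}}{4\pi\sinh F_0t}\,e^{-\frac14F_0\coth(F_0t)|x_0|^2}
\]
times a plane wave of modulus one and frequency $|F_0x_0|$. The terms $x_0\ne0$ integrate in $t$ to $O(e^{-c\mu})$ in $C^2$. The term $x_0=0$ is $(4\pi t)^{-1}e^{-\mu^2t}(1+O(|F_0|t))$, which gives the stated coefficient.
\end{proof}

Write a field in Coulomb gauge as $\alpha=a+\alpha'$, $\sigma=M_*+\sigma'$, and put $v=(\alpha',\sigma')$. Then $\D=\D_0+\D_v$ and
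\[
\nabla^*\nabla+|\sigma|^2=\Omega^2+F_0+W_v+|v|^2,\qquad W_v=\bar\alpha'B_0+\alpha'B_0^*+M_*\bar\sigma'+\bar M_*\sigma' .
\]
The operator $W_v$ is symmetric. By Lemma~\ref{lm:norm}(c), $\Omega^{-1/10}W_v\Omega^{-11/10}$ and its adjoint are bounded. Interpolation and Lemma~\ref{lm:norm}(a) give, for any function $y$,
\begin{equation}
\begin{gathered}
\|\Omega^{-3/5}W_v\Omega^{-3/5}\|\le C\|v\|_\circ,\qquad \|\Omega^{-1}W_v\Omega^{-1}\|_3\le C\mu^{-\delta}\|v\|_\circ,\\
\|\Omega^{-1}y\,\Omega^{-1}\|_{3/2}\le C\mu^{-\delta}\|y\|_\circ .
\end{gathered}\label{eq:W}
\end{equation}
On $h=F-F_0$, with the odd fields zero, the linear and quadratic terms of $\log Z$ are
\begin{align*}
\ell(v)&=\Trw(S_0\D_v)-\Trw(G_0W_v),\\
\fb(v)&=-\tfrac12\Trw(S_0\D_v)^2+\tfrac12\Trw(G_0W_v)^2-\Trw(G_0|v|^2).
\end{align*}

\begin{lemma}\label{lm:loop}
$|\ell(v)|\le C(1+|k|)\mu^{-1}\|v\|_\circ$. Also $\fb(v)=\fb(v,v)$ for a real-bilinear form with $|\fb(v,v')|\le C\mu^{-\delta}\|v\|_{L^2}\|v'\|_{H^{3/5}}$.
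\end{lemma}
\begin{proof}
The first claim follows from Eq.~\eqref{eq:first} with $dh=F-F_0$, and Lemma~\ref{lm:norm}(d).

By cyclicity, the first two terms of $\fb$ are sums of traces $\Trw(XfYf')$. Here $f,f'$ are among $\alpha',\bar\alpha',\sigma',\bar\sigma'$. Up to a phase and an error $O(\Omega^{-2})$, each of $X,Y$ is an entry of $S_0$. Move $Y$ past $f'$ using $[S_0,f']=-S_0[\D_0,f']S_0$. This leaves $\Trw(YXff')$ and errors of the types
\[
\Tr\big(O(\Omega^{-i})\,f\,O(\Omega^{-j})\,f''\big),\ \ \{i,j\}=\{1,2\},\qquad\text{and}\qquad\Tr\big(O(\Omega^{-3})ff'\big),
\]
where $f''$ is $f'$ or a first derivative of it.

If $B_0$ and $B_0^*$ commuted, the terms $\Trw(YXff')$ would cancel the last term of $\fb$. Indeed, for commuting entries $\det\D=B^*B+|\sigma|^2$, and $\fb$ is the quadratic term of the logarithm of the ratio of the two sides. Each commutator produces $F_0\,O(\Omega^{-4})=O(\Omega^{-3})$, an error of the second type.

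By Lemma~\ref{lm:norm}(b) with exponents $(1,\frac12)$, the first type is at most $C\mu^{-\delta}\|f\|_{H^{-2/5}}\|f''\|_{H^{-2/5}}$. With exponents $(\frac32,0)$, the second is at most $C\mu^{-\delta}\|f\|_{L^2}\|f'\|_{L^2}$.
\end{proof}

\section{The Fermion Determinant}
Proposition~\ref{pr:dom} is the main deterministic estimate. It is used here at fixed cutoff, and again in Section~\ref{sc:limit}.

\subsection{Domination by the Boson Determinant}
For $\phi=(\phi_1,\dots,\phi_N)$, the operator on all the fermions and its reference operator are
\[
\DD=\begin{pmatrix}\D^{\oplus N}&-\sqrt2g\,\phi P_\kappa\\ \sqrt2g\,P_\kappa\phi^*&\dsl\end{pmatrix},\qquad \DD_0=\D_0^{\oplus N}\oplus(\dsl+P_0).
\]
Put $K(v,\phi,\kappa)=\Omega^{1/2}\DD_0^{-1}(\DD-\DD_0)\Omega^{-1/2}$. By Lemma~\ref{lm:norm}(c), it has the form $\Omega^{-2/5}X\Omega^{-2/5}$ with $X$ bounded. Hence
\begin{equation}
\begin{gathered}
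\|K\|_3\le C+C\mu^{-\delta}(\|v\|_\circ+\|\phi\|_\circ),\\
\|K(v,\phi,\kappa)-K(v',\phi',\kappa')\|_3\le C\big(\|v-v'\|_\circ+\|\phi-\phi'\|_\circ+\kappa^{-\delta}\|\phi\|_\circ\big)
\end{gathered}\label{eq:K}
\end{equation}
for $\kappa\le\kappa'$. The last term is absent if $\kappa=\kappa'$.

Let $H_+=\nabla^*\nabla+|\sigma|^2+1$. The diamagnetic inequality \cite{Simon79} states that $|e^{-tH_+}(x,x')|\le e^{-t}e^{t\Delta}(x,x')$. It gives $\Tr H_+^{-2}\le C$. Splitting $\int e^{-tH_+}dt$ at $t=\kappa^{-2}$ also gives, for $\kappa\geq1$,
\begin{equation}
H_+^{-1}\le\kappa^{-2}+Y,\qquad Y\ge0,\quad Y(x,x)\le C\log2\kappa .\label{eq:dia}
\end{equation}

\begin{proposition}\label{pr:dom}
There is a $C_0$ with the following property. Let $v,\phi$ be smooth, let $R\ge2$ bound $\|v\|_\circ+\|\phi\|_\circ$, and let $K=K(v,\phi,\kappa)$ with $\kappa\geq1$. If $\|K'-K\|_3\le R^{-C_0}$, then
\[
\big|\detr(1+K')\,e^{\ft(K)}\big|\le(R\mu)^{C(1+|k|)}\Det(G_0H_+)^N\exp\big(C\log(2\kappa)\|\phi\|_{L^2}^2\big).
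\]
The same holds for $\D$ in place of $\DD$, with $N=1$ and $\phi=0$.
\end{proposition}
\begin{proof}
By density, assume $K'$ comes from an operator $\DD'$ with $\DD'-\DD$ smoothing. For any $X$ let $\hat X=\left(\begin{smallmatrix}0&-X^*\\X&0\end{smallmatrix}\right)$, which is skew-adjoint. Then $\Det(\hat\DD_0^{-1}\hat\DD')=|\Det(\DD_0^{-1}\DD')|^2$. Take $\Pi=\Pi_n$ with $n=R^{C_1}$.

\emph{Step 1.} Adding $\Pi$ to $\hat\DD'$ does not decrease the modulus of this determinant. Indeed, if the determinant is nonzero, it is multiplied by $\det(1+\Pi\hat\DD'^{-1}\Pi)$, and $\Pi\hat\DD'^{-1}\Pi$ is skew-adjoint. The operator $\hat\DD_0^{-1}\hat\DD'$ is block diagonal and $\hat\DD_0^{-1}\Pi$ is off-diagonal. So adding $\Pi$ changes $\ft$ only by $-\frac12\Tr(\hat\DD_0^{-1}\Pi)^2=O(\log n\mu)$. Therefore
\[
|\detr(1+K')|^2\le(n\mu)^C\big|\detr\big(\hat\DD_0^{-1}(\hat\DD'+\Pi)\big)\big|.
\]

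\emph{Step 2.} The inverse $G=(\hat\DD+1)^{-1}$ has norm at most one. Put $x=\|\Omega^{1/2}G\Omega^{1/2}\|$. Expand $G$ to second order around $\hat\DD_0^{-1}$, and use Lemma~\ref{lm:norm}(c) and interpolation:
\[
x\le CR^2\big(1+\|\Omega^{1/10}G\Omega^{1/10}\|\big)\le CR^2(1+x^{1/5}).
\]
So $x\le R^C$. After conjugation by $\Omega^{1/2}$, the operator $\hat\DD_0^{-1}(\hat\DD+1)$ thus has an inverse of norm at most $R^C$. It differs from $\hat\DD_0^{-1}(\hat\DD'+\Pi)$ by $O(R^{-C_0}+n^{-1/3})$ in $\|\cdot\|_3$. For large $C_0$ and $C_1$, Eq.~\eqref{eq:det3} shows that the two values of $|\detr|$ agree within a factor of $2$. As in Step 1, adding $1$ to $\hat\DD$ changes $\ft$ by $-\frac12\Trw\hat\DD_0^{-2}=O(\log\mu)$. Hence
\[
\big|\detr(1+K')e^{\ft(K)}\big|^4\le(R\mu)^C\big|\Det\big(\hat\DD_0^{-1}(\hat\DD+1)\big)\big|^2=(R\mu)^C\Det\big((-\hat\DD_0^2)^{-1}(1-\hat\DD^2)\big).
\]

\emph{Step 3.} The operator $1-\hat\DD^2$ is $(1+\DD^*\DD)\oplus(1+\DD\DD^*)$. Compare it with the operator $X$ that is $H_+$ on the $4N$ matter components and $1-\Delta$ on the four gaugino components. The difference has order zero, so Eq.~\eqref{eq:concave} applies, and only the diagonal entries contribute to the trace. Now
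\[
1+\D^*\D=H_++\begin{pmatrix}-F&\partial\sigma\\ \overline{\partial\sigma}&F\end{pmatrix},
\]
and the last matrix is traceless. The same is true for $\D\D^*$. What remains of the trace is a constant multiple of
\[
\sum_{i}\sum_{|p|\le\kappa}\langle\phi_ie_p,H_+^{-1}\phi_ie_p\rangle+\|\phi\|_{L^2}^2\sum_{|p|\le\kappa}\frac1{1+|p|^2}.
\]
By Eq.~\eqref{eq:dia} this is at most $C\log(2\kappa)\|\phi\|_{L^2}^2$. Finally,
\[
\Det\big((-\hat\DD_0^2)^{-1}X\big)=C\Det(G_0H_+)^{4N}\Det(1-2F_0G_0')^{2N}.
\]
The last factor is at most $\mu^{C|k|}$, by Eq.~\eqref{eq:concave} and Lemma~\ref{lm:norm}(d).
\end{proof}

\subsection{Convergence at Fixed Cutoff}
In this subsection constants may depend on $k$ and $\Lambda$. Let $x$ denote the nonconstant bosonic modes, and let $h_0=\int h$.

\begin{lemma}\label{lm:growth}
(a) On the contour of Eq.~\eqref{eq:def}, the Grassmann coefficients of $Z$ are bounded by a polynomial in $|M|,|x|,|D_0|$.

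(b) There is an $\epsilon>0$ such that, for large $|M|$ and $|x|,|h_0|\le|M|^\epsilon$, $Z$ is holomorphic in $h_0$ and $Z=M^{-k}|M|^{h_0/2\pi}(1+O(|M|^{-\delta}))$ coefficientwise.
\end{lemma}
\begin{proof}
(a) Here $H=H_++iD$, so $|\Det(G_0H)|\ge\Det(G_0H_+)$ by Eq.~\eqref{eq:concave}. The coefficients of the first numerator in Eq.~\eqref{eq:Z} are combinations of derivatives of $X\mapsto\Det(S_0(\D+X))$ at $0$. The directions are matrices with entries $e_pH^{-1}e_{p'}$. Since $H_+\ge1$, the norm $\|\Omega H^{-1}\Omega\|$ is polynomially bounded, and hence so is $\|\Omega^{-1/2}X\Omega^{-1/2}\|_1$ for these directions. Apply Proposition~\ref{pr:dom} for $\D$, and Cauchy's estimates on discs of inverse polynomial radius.

(b) By Eq.~\eqref{eq:W} and Lemma~\ref{lm:norm}, both $\D$ and $H$ are invertible and both factors $\detr$ are $1+O(\mu^{-\delta})$. So is $\det(1-H^{-1}\beta S\gamma)$. By Lemma~\ref{lm:loop} and Eq.~\eqref{eq:W}, the terms $\ft$ sum to $-h_0\Trw G_0+O(\mu^{-\delta})$. Now use Lemma~\ref{lm:norm}(d).
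\end{proof}

\begin{proposition}\label{pr:ward}
The integral in Eq.~\eqref{eq:def} converges, and $\langle Q\OO\rangle_{k,\Lambda}=0$. This remains true if $\EE'_g$ is replaced by $\EE'_{\tau g}$, $0<\tau\le1$. The integrand of the $M$ integral is $O(|M|^{-j})$ for every $j$, uniformly in $\tau$.
\end{proposition}
\begin{proof}
By Lemma~\ref{lm:growth}(a), the region where $|x|$ or $|D_0|$ exceeds $\frac12|M|^\epsilon$ contributes $O(e^{-|M|^\epsilon})$. In the rest, move the $h_0$ contour to $\operatorname{Re}h_0=-b$, with $b$ any large constant. By Lemma~\ref{lm:growth}(b), the horizontal segments contribute $O(e^{-|M|^\epsilon})$, and the new contour contributes $O(|M|^{C-Nb/2\pi})$. This proves the decay.

The integrand for $Q\OO$ is $Q(\OO Z^Ne^{-\cS})$. Integrate over every variable except $M$, using Gaussian decay and periodicity in $a$ to integrate by parts. The only surviving term of $Q$ is the one containing $\partial/\partial\bar M$. So the result is the distributional $\bar M$-derivative of a rapidly decreasing function, and its integral vanishes.
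\end{proof}

\section{The Density}
This section restores the scalar field $\phi$ and writes Eq.~\eqref{eq:def} as a Gaussian expectation. The facts on Gaussian polynomials are in \cite{Janson97}.

Fix a probability space carrying all the nonconstant modes of $F$ and $\sigma$, with the law above, and an independent complex white noise $\xi$ on $L^2(L)^N$. Let $v_\kappa$ be $v$ with the modes $|p|>\kappa$ removed, and put
\[
c_\kappa=3g^2\sum_{0<|p|\le\kappa}|p|^{-2}.
\]
This is the pointwise variance of $v_\kappa$.

Call a family of random variables \emph{tame} if $\EE|X|^j\le((2+|k|)j)^{Cj}$ for all $j\ge1$, with $C$ independent of all parameters. Sums and products of tame families are tame. If $n^\delta X_n$ is a tame family, then $\sup_nn^{\delta/2}|X_n|$ is tame. By hypercontractivity, a polynomial of bounded degree in Gaussian variables is tame if its $L^2$ norm is. The same holds conditionally on the other variables.

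A computation of pointwise variances now gives a tame $R\ge2+|F_0|$, independent of $\Lambda$, with two properties. It bounds $\|v_\kappa\|_\circ$ and $\||v_\kappa|^2-c_\kappa\|_\circ$. Also, each of these two fields changes by at most $R\kappa^{-\delta}$ in $\|\cdot\|_\circ$ when $\kappa$ is increased.

Put $m=C_2\log R$ and $y_\kappa=|v_\kappa|^2-c_\kappa+F_0+m$, and define
\[
H_\kappa=H_+(v_\kappa)-1-c_\kappa+m=\Omega^2+W_{v_\kappa}+y_\kappa,\qquad K^b_\kappa=\Omega^{-1}H_\kappa\Omega^{-1}-1 .
\]

\begin{lemma}\label{lm:mass}
For large $C_2$ and all $\kappa$, both $H_\kappa$ and $H_+(v_\kappa)$ are at least $1$ and at least $R^{-C}\Omega^2$.
\end{lemma}
\begin{proof}
Eq.~\eqref{eq:W} gives $H_+(v_\kappa)\ge\frac12\Omega^2-CR^{5/2}$. Since also $H_+\ge1$, it follows that $H_+(v_\kappa)\ge R^{-C}\Omega^2$. Let $\kappa_1=\min(\kappa,\lceil R^{C_1}\rceil)$. For large $C_1$, Eq.~\eqref{eq:W} gives $\pm(H_\kappa-H_{\kappa_1})\le\frac12H_+(v_{\kappa_1})$. So $H_\kappa\ge\frac12H_+(v_{\kappa_1})+m-c_{\kappa_1}-1$. Choose $C_2$ so that $m\ge c_{\kappa_1}+2$.
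\end{proof}

Set $\phi=\Omega^{-1}(1+K^b_\Lambda)^{-1/2}\xi$. Given $v$, its components are independent Gaussians with covariance $G=H_\Lambda^{-1}$. The resolvent expansion to second order, with Eq.~\eqref{eq:W}, gives
\begin{equation}
G\le R^C\Omega^{-2},\qquad G_1:=G-G_0=\Omega^{-7/5}X\Omega^{-7/5},\quad\|X\|\le R^C .\label{eq:G}
\end{equation}
By the first inequality, the pointwise variances of $\jp^{-1/10}\iota\phi$ and $\jp^{-1/10}\iota\Pi_n\phi$ are at most $R^C$. That of $\jp^{-1/10}\iota(1-\Pi_n)\phi$ is at most $R^Cn^{-1/10}$. So $\|\phi\|_\circ$, $\|\Pi_n\phi\|_\circ$ and $n^\delta\|\phi-\Pi_n\phi\|_\circ$ are tame.

Colons will denote Wick ordering with respect to $G$. For a bounded operator $Y$ and a smooth function $f$ define
\[
[Y]=\wick{\langle\phi,Y\phi\rangle}+N\Tr(G_1Y),\qquad J(f)=[f]+N\Trw(G_0f).
\]
Thus $J$ is the renormalized $|\phi|^2$. Its definition is the renormalization of $r$. By Eq.~\eqref{eq:G} and Lemma~\ref{lm:norm}(a), the conditional $L^2$ norm of $[Y]$ satisfies
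\begin{equation}
\|[Y]\|_{L^2(\xi)}\le R^C\mu^{-\delta}\|\Omega^{-1/5}Y\Omega^{-1/5}\| .\label{eq:bracket}
\end{equation}

With $s=1+c_\Lambda-m$, one has $H=H_\Lambda+s+iD$. The Gaussian formula for $\det_2$ gives
\[
\Det\big(G_0(H-\beta S\gamma)\big)^{-N}=\Det(G_0H_\Lambda)^{-N}\,\EE_\xi\exp\big(-J(s+iD)+\langle\phi,\beta S\gamma\phi\rangle\big).
\]
Insert this in Eq.~\eqref{eq:def} and integrate over $D$, $\beta$ and $\gamma$. The odd integral is a constant times the determinant of $\dsl+2g^2P_\Lambda\phi^*S\phi P_\Lambda$, which is the Schur complement in $\DD$. For $\OO$ depending only on $F$ and $\sigma$, the result is
\begin{equation}
\langle\OO\rangle_{k,\Lambda}=\frac{e^{-F_0^2/2g^2+rF_0}}{4\sqrt{2\pi}\,g^3}\int_\CC\frac{d^2M}\pi\int_\cJ\frac{d^2a}\pi\ \EE[\OO\rho_\Lambda],\label{eq:rep}
\end{equation}
where, with $K_\kappa=K(v_\kappa,\phi,\kappa)$,
\begin{align}
\rho_\Lambda&=M_*^{-Nk}\,\frac{\detr(1+K_\Lambda)}{\detr(1+K^b_\Lambda)^N}\,e^{U_\Lambda},\nonumber\\
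U_\kappa&=\ft(K_\kappa)-N\ft(K_\kappa^b)+(m-c_\kappa)J(1)-\tfrac{g^2}2\|P_\kappa J-r\|_{L^2}^2 .\label{eq:rho}
\end{align}
The term $\ft(K_\kappa)$ extends continuously to rough $\phi$, by Eq.~\eqref{eq:Uexp} below. For $\kappa<\Lambda$, the fields $\phi$ and $J$ in $U_\kappa$ are still those at cutoff $\Lambda$.

Taking for $\OO$ any bounded function of $(\alpha,\sigma,\phi)$ in Eq.~\eqref{eq:rep} defines a complex measure $\nu_{k,\Lambda}$ on these fields. Proposition~\ref{pr:stab} will show that it is finite. It does not depend on the auxiliary mass $m$, because the factor $\Det(G_0H_\Lambda)^{-N}e^{mJ(1)}$ compensates for the change in the law of $\phi$.

Insertions of $D$ become polynomials in the $J(e_p)$. Correlation functions of the fermions are obtained by replacing $\DD$ with $\DD+X$, for $X$ smoothing and of finite rank, and differentiating at $X=0$.

\section{Cancellation of the Divergences}
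Only Proposition~\ref{pr:U} and Eq.~\eqref{eq:Uexp} are needed after this section.

For an operator $Y$ and a set $I$ of modes, write $Y^{(p)}=e_{-p}Ye_p$ and $Y^{(I)}=\sum_{p\in I}Y^{(p)}$. The gaugino loop produces the operators
\[
T_0=M_*G_0+\bar M_*G_0',\qquad T_p=|p|^{-2}\big(\hat p\,G_0B_0^*+\bar{\hat p}\,B_0G_0\big)^{(p)}\quad(p\ne0).
\]
Put
\[
U^\flat=-3-NF_0\Trw G_0-\tfrac{g^2}2(J(1)-r)^2 .
\]
Expanding the traces in Eq.~\eqref{eq:rho} gives
\begin{align}
U_\kappa-U^\flat={}&N\ell(v_\kappa)+N\Tr(G_0W_{v_\kappa}G_0y_\kappa)+\tfrac N2\Tr(G_0y_\kappa)^2+m[1]+2g^2\langle\phi,T_0\phi\rangle\nonumber\\
&+N\fb(v_\kappa)+g^2\!\!\sum_{0<|p|\le\kappa}\!\!\Big(2\langle\phi,T_p\phi\rangle-\tfrac12|J(e_p)|^2-3|p|^{-2}[1]\Big).\label{eq:Uexp}
\end{align}

\begin{proposition}\label{pr:U}
The variables $\mu^\delta(U_\Lambda-U^\flat)$ and $\kappa^\delta(U_\Lambda-U_\kappa)$, $\kappa\le\Lambda$, are tame.
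\end{proposition}
\begin{proof}
The first line of Eq.~\eqref{eq:Uexp} has both properties. This follows from Lemma~\ref{lm:loop}, Eqs.~\eqref{eq:W} and~\eqref{eq:bracket}, and $T_0=O(\Omega^{-1})$. Also $\mu^\delta\fb(v_0)$ is tame.

Let $I=\{\kappa<|p|\le\kappa'\}$ with $\kappa'\le2\kappa+1$. Call a variable \emph{small} if its product with $(\mu(1+\kappa))^\delta$ is tame. By dyadic summation, it suffices to show that the increment of the second line from $\kappa$ to $\kappa'$ is small. Write $v_I=v_{\kappa'}-v_\kappa$, $P_I=P_{\kappa'}-P_\kappa$, and
\[
\Sigma=\sum_{p\in I}\big(3|p|^{-2}+G_0^{(p)}-2T_p\big).
\]
Since $\langle\phi,T_p\phi\rangle=[T_p]+N\Tr G_0T_p$, the increment equals
\begin{align*}
&N\big\{\fb(v_{\kappa'})-\fb(v_\kappa)-\EE\fb(v_I)\big\}-g^2[\Sigma]\\
&\quad-\tfrac{g^2}2\big\{\|P_IJ\|^2_{L^2}-2[G_0^{(I)}]-N\Tr G_0G_0^{(I)}\big\}+Nz,
\end{align*}
where
\[
z=\EE\fb(v_I)-\tfrac{g^2}2\Tr G_0G_0^{(I)}+2g^2\sum_{p\in I}\Tr G_0T_p .
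\]
The first three lemmas below treat $z$, $[\Sigma]$ and the second brace.

The first brace has mean zero. By Lemma~\ref{lm:loop}, the kernel of its quadratic part, in terms of standard Gaussians, has the form $\jp^{-1}Y\jp^{-2/5}$ with $\|Y\|\le C\mu^{-\delta}$. At least one side is restricted to $I$. H\"older's inequality with $\frac12=\frac13+\frac16$ bounds its Hilbert-Schmidt norm by $C(\mu(1+\kappa))^{-\delta}$. The linear part, which comes from the constant $M-M_*$, has norm at most $C(1+|k|)(\mu(1+\kappa))^{-\delta}$. So the first brace is small.
\end{proof}

\begin{lemma}
$z=0$.
\end{lemma}
\begin{proof}
Expand $\log Z$ about the constant background, in the modes $I$ of the whole gauge multiplet, with $h=F-F_0+iD$. Since $Q$ acts linearly on these modes, the quadratic term $L_2$ satisfies $QL_2=0$. It consists of
\[
\fb(v_I)-\tfrac12\Tr(G_0D)^2+\Tr(G_0\beta S_0\gamma)
\]
and terms linear in $D$. So $z=\EE'_gL_2$, which is proportional to $g^2$. On the other hand, $\cS'$ is $Q$-exact and the numbers of even and odd modes agree. The $g$-derivative of $\EE'_gL_2$ is therefore the Gaussian integral of a $Q$-exact polynomial, which is zero.
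\end{proof}

\begin{lemma}
$[\Sigma]$ is small.
\end{lemma}
\begin{proof}
Since $\|B_0G_0^{1/2}\|\le1$, one has $\pm T_p\le|p|^{-2}+G_0^{(p)}$. For every $\epsilon>0$,
\[
G_0\le(1+\kappa)^{-2}+(1+\kappa)^\epsilon\,\Omega^{-2-\epsilon}.
\]
So Lemma~\ref{lm:norm}(b) gives $\|\Sigma\|\le C_\epsilon(1+\kappa)^\epsilon$.

Next, $B_0^{(p)}=B_0+\hat p$. The summand of $\Sigma$ is therefore
\[
3\big(|p|^{-2}-G_0^{(p)}\big)-2|p|^{-2}\big(\hat p\,G_0^{(p)}B_0^*+\bar{\hat p}\,B_0G_0^{(p)}\big).
\]
Moreover $G_0^{(p)}=(|p|^2+E)^{-1}$ with $E=\bar{\hat p}B_0+\hat pB_0^*+\Omega^2=|p|\,O(\Omega^2)$. Hence
\[
G_0^{(p)}=\sum_{j=0}^3(-E)^j|p|^{-2j-2}+|p|^{-8}E^2G_0^{(p)}E^2 .
\]
It follows that the summand, placed between two factors $\Omega^{-6}$, has norm $O(|p|^{-3})$. Thus $\|\Omega^{-6}\Sigma\Omega^{-6}\|\le C(1+\kappa)^{-1}$. Interpolation gives $\|\Omega^{-1/5}\Sigma\Omega^{-1/5}\|\le C(1+\kappa)^{-\delta}$, and Eq.~\eqref{eq:bracket} applies.
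\end{proof}

\begin{lemma}
$\|P_IJ\|_{L^2}^2-2[G_0^{(I)}]-N\Tr G_0G_0^{(I)}$ is small.
\end{lemma}
\begin{proof}
Write $J=j+t$, with $j=\wick{|\phi|^2}$ and $t(f)=N\Trw Gf$. By Wick's theorem and the symmetry $I=-I$, the expression equals
\[
\wick{\|P_Ij\|^2}+2j(P_It)+\|P_It\|^2+2\,\wick{\langle\phi,G_1^{(I)}\phi\rangle}+N\Tr G_1G_1^{(I)} .
\]
Each term is estimated using Eq.~\eqref{eq:G} and Lemma~\ref{lm:norm}(b).

With exponents $(1,1)$, the variable $j(f)$ has conditional $L^2$ norm at most $R^C\mu^{-\delta}\|f\|_{H^{-9/10}}$. So the covariance matrix of $(j(e_p))_{p\in I}$ has operator norm at most $R^C\mu^{-\delta}(1+\kappa)^{-9/5}$. It has $O((1+\kappa)^2)$ rows, so its Hilbert-Schmidt norm is at most $R^C\mu^{-\delta}(1+\kappa)^{-4/5}$. A constant times this norm bounds the conditional $L^2$ norm of the first term.

Next,
\[
|\Tr G_1f|\le R^C\|\Omega^{-6/5}\|_2\|\Omega^{-1/5}f\Omega^{-7/5}\|_2\le R^C\mu^{-\delta}\|f\|_{H^{-1/10}}.
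\]
With Lemma~\ref{lm:norm}(d), this shows that $\|P_It\|$ is small. So the second and third terms are small.

Finally $\pm G_1^{(I)}\le R^CY$, where $Y=(\Omega^{-14/5})^{(I)}$ has norm at most $C$. Taking $u=6/5$,
\[
\Tr(Y\Omega^{-14/5})=\sum_{p\in I}\|\Omega^{-7/5}e_p\Omega^{-7/5}\|_2^2\le C\mu^{-\delta}(1+\kappa)^{-2/5}.
\]
This bounds the fifth term. It also bounds the fourth, because $\|\Omega^{-1}Y\Omega^{-1}\|_2^2\le\|Y\|\Tr(Y\Omega^{-4})$.
\end{proof}

\section{The Large Cutoff Limit}\label{sc:limit}
The preceding estimates combine to give a pointwise bound on the density, and convergence follows from it.

\begin{proposition}\label{pr:stab}
There is a tame $\cR\ge2$ such that
\[
|\rho_\Lambda|\le\exp\big(C(1+|k|)\log^3\cR-c\log^2\mu\big).
\]
The same bound holds with $\DD+X$ in place of $\DD$ if $\|X\|_1\le\cR^{-C}$.
\end{proposition}
\begin{proof}
Choose a tame $\cR\ge R$ which, for all $n$ and all $\kappa\le\Lambda$, bounds
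\begin{gather*}
\|\phi\|_\circ,\quad\|\Pi_n\phi\|_\circ,\quad n^\delta\|\phi-\Pi_n\phi\|_\circ,\quad n^\delta|[1-\Pi_n]|,\\
\mu^\delta|[1]|,\quad\mu^\delta|U_\Lambda-U^\flat|,\quad\kappa^\delta|U_\Lambda-U_\kappa| .
\end{gather*}
Let $\epsilon>0$ be a small constant.

\emph{Case 1: $\cR\le\mu^\epsilon$.} Then $\|K_\Lambda\|_3\le C$, $\|K^b_\Lambda\|_3\le\frac12$ and $|U_\Lambda-U^\flat|\le1$. By Lemma~\ref{lm:norm}(d),
\[
\mu^{-Nk}e^{-NF_0\Trw G_0}\le C,\qquad J(1)=-\tfrac N{2\pi}\log\mu+O(1).
\]
So $|\rho_\Lambda|\le Ce^{-g^2(J(1)-r)^2/2}\le Ce^{-c\log^2\mu}$.

\emph{Case 2: $\mu<\cR^{1/\epsilon}$.} Now $\log\mu\le C\log\cR$, so the term $c\log^2\mu$ can be ignored. Take $\kappa=\min(\Lambda,\lceil\cR^{C_3}\rceil)$ and $n=\lceil\cR^{C_4}\rceil$, with $C_3$ large and $C_4$ much larger. Put $K=K(v_\kappa,\Pi_n\phi,\kappa)$. Four comparisons follow.
\begin{itemize}
\item $|U_\Lambda-U_\kappa|\le1$.
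\item By Lemma~\ref{lm:mass} and Eqs.~\eqref{eq:det3} and~\eqref{eq:W}, $\detr(1+K_\Lambda^b)$ and $\detr(1+K_\kappa^b)$ agree within a factor of $2$.
\item By Eq.~\eqref{eq:K}, $K_\Lambda$ is close enough to $K$ for Proposition~\ref{pr:dom} to apply.
\item $|\ft(K_\kappa)-\ft(K)|\le C\kappa^C\cR^2n^{-\delta}\le1$, because $\phi$ enters $\ft$ only through the terms $\langle\phi,T_p\phi\rangle$ with $|p|\le\kappa$.
\end{itemize}
In addition,
\[
\|\Pi_n\phi\|_{L^2}^2=J(1)-[1-\Pi_n]-N\Trw G_0+N\Tr\Pi_nG_0\le J(1)+C\log\cR .
\]
Drop the nonconstant modes of $\|P_\kappa J-r\|^2$, and note $m,c_\kappa\le C\log\cR$. With $H_+=H_+(v_\kappa)$, Proposition~\ref{pr:dom} gives
\begin{align*}
|\rho_\Lambda|\le{}&\cR^{C(1+|k|)}\Big(\frac{\Det G_0H_+}{\Det G_0H_\kappa}\Big)^N\\
&\times\exp\Big(C\log\cR\,\big(|J(1)|+\log\cR\big)-\tfrac{g^2}2(J(1)-r)^2\Big).
\end{align*}
The exponential is at most $e^{C\log^2\cR}$.

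It remains to bound the ratio of determinants. Write $H_\kappa=H_+-s$, where $|s|\le C\log\cR$. Since $H_\kappa\ge1$, the logarithm of the ratio satisfies
\[
s\Trw H_+^{-1}-\log\operatorname{det}_2(1-sH_+^{-1})\le s\Trw H_+^{-1}+(1+|s|)^3\Tr H_+^{-2}.
\]
The last term is $O(\log^3\cR)$. For the first, write
\[
\Trw H_+^{-1}=\Tr\Pi_nH_+^{-1}+\Trw G_0-\Tr\Pi_nG_0+\Tr(1-\Pi_n)(H_+^{-1}-G_0).
\]
The first three terms are $O(\log\cR)$, by Eq.~\eqref{eq:dia} at scale $n\mu$ and Lemma~\ref{lm:norm}. The expansion that gave Eq.~\eqref{eq:G} bounds the fourth by $\cR^Cn^{-4/5}\le1$. This proves the bound.

Adding $X$ changes $K_\Lambda$ by $O(\cR^{-C})$ in trace norm and changes $\ft$ by $O(1)$. Both cases go through as before.
\end{proof}

\begin{theorem}\label{th:main}
For every flat torus, $N\ge1$, $g>0$ and $r\in\mathbb R$, the following hold.
\begin{enumerate}
\item[(a)] For each $k$, the measures $\nu_{k,\Lambda}$ converge weakly as $\Lambda\to\infty$ to a finite complex measure $\nu_k$ on fields $(\alpha,\sigma,\phi)$ of Sobolev class $H^{-1}$.
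\item[(b)] The total variations of $\nu_{k,\Lambda}$ and $\nu_k$ are at most
\[
\exp\big(-2\pi^2k^2/g^2+C(1+|k|)\log^3(2+|k|)\big).
\]
\item[(c)] All correlation functions of smeared bosonic and fermionic fields converge. In particular $\langle\OO\rangle_k=\lim_\Lambda\langle\OO\rangle_{k,\Lambda}$ exists for every polynomial $\OO$ in the smeared gauge multiplet. It obeys the bound in (b), with $C$ depending on $\OO$. Hence
\[
\langle\OO\rangle=\sum_{k\in\mathbb Z}q^k\langle\OO\rangle_k
\]
converges absolutely for every $q\in\CC\setminus\{0\}$.
\item[(d)] The limit is supersymmetric: $\langle Q\OO\rangle_k=0$.
\end{enumerate}
\end{theorem}
\begin{proof}
Fix $k,a,M$. Almost surely $v_\Lambda$ and $y_\Lambda$ converge in $\|\cdot\|_\circ$. So $\Omega^{2/5}K^b_\Lambda\Omega^{2/5}$ converges in norm, while $1+K_\Lambda^b\ge R^{-C}$. It follows that $(1+K^b_\Lambda)^{-1/2}$ converges in norm and $G_1$ converges in trace norm. Hence $\phi$ converges in probability in $\|\cdot\|_\circ$, and so does $[Y]$ for each bounded $Y$.

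By Eq.~\eqref{eq:K}, $K_\Lambda$ converges in probability in $\|\cdot\|_3$. By Eq.~\eqref{eq:Uexp}, $U_\kappa$ converges in probability for each fixed $\kappa$. Proposition~\ref{pr:U} then shows that $U_\Lambda$ converges. So $\rho_\Lambda$ converges in probability.

Tameness and Markov's inequality give $\mathbb P(\cR>x)\le\exp(-x^c)$ for $x\ge(2+|k|)^C$. Proposition~\ref{pr:stab} therefore yields
\[
(\EE|\rho_\Lambda|^2)^{1/2}\le\exp\big(C(1+|k|)\log^3(2+|k|)-c\log^2\mu\big).
\]
So $\rho_\Lambda$ converges in $L^1$, also after multiplication by any tame variable that converges in probability. The bound is integrable in $M$ against any polynomial. Dominated convergence in Eq.~\eqref{eq:rep} gives (a), (b) and the bosonic part of (c).

Derivatives in $X$ converge in probability for the same reasons. By Cauchy's estimates on discs of radius $\cR^{-C}$, they obey the bound of Proposition~\ref{pr:stab} with a larger $C$. This completes (c). Part (d) is the limit of Proposition~\ref{pr:ward}.
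\end{proof}

\begin{remark}
The action in Eq.~\eqref{eq:action} contains the topological term $-2\pi rk$. The usual action with theta angle $\theta$ corresponds to $q=e^{-2\pi r+i\theta}$.
\end{remark}

\section{The Quantum Cohomology of Projective Space}\label{sc:qc}

\begin{theorem}\label{th:qc}
Let $f_1,\dots,f_n$ be smooth functions of integral one. Then $\langle\sigma(f_1)\cdots\sigma(f_n)\rangle_k$ equals $N$ if $n=Nk$ and vanishes otherwise. Consequently
\[
\langle\sigma(f_1)\cdots\sigma(f_n)\rangle=\sum_{z^N=q}z^n ,
\]
and in particular $\langle1\rangle=N$.
\end{theorem}
\begin{proof}
By Theorem~\ref{th:main} it suffices to prove this at each cutoff. The observable is $Q$-closed. Replace $\EE'_g$ by $\EE'_{\tau g}$. The Gaussian normalization is independent of $\tau$, since the numbers of even and odd modes agree. So differentiating in $\tau$ inserts a multiple of the $Q$-exact polynomial $\cS'$, and the derivative vanishes by Proposition~\ref{pr:ward}. Now rescale the nonconstant modes by $\tau$ and let $\tau\to0$. Lemma~\ref{lm:growth} and the uniform decay in $M$ justify dominated convergence. Only the constant modes remain, and the observable becomes $M^n$.

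Take the coefficient of $\lambda\bar\lambda$ in $Z^Ne^{-\cS_0}$ and integrate it against $d^2a/\pi$. Write the result as $V_0+\eta\chi V_1$, with $V_0,V_1$ functions of $M$ and $h$. The terms of $Q$ that differentiate in $a$ integrate to zero. So $QZ=0$ gives
\[
hV_1=\partial V_0/\partial\bar M .
\]
The contour is $\operatorname{Re}h=2\pi k+1$, on which $h\ne0$. By Stokes' theorem the correlation function is
\[
\lim_{t\to\infty}\frac1{2\pi i}\int_{|M|=t}M^n\,dM\int\frac{dh}{2\pi i}\,\frac{V_0(M,h)}h .
\]
Move the $h$ contour far to the left, as in the proof of Proposition~\ref{pr:ward}. Up to an error $O(t^{-j})$ for every $j$, the inner integral is $0$ if $k<0$. If $k\ge0$ it is the residue $V_0(M,0)$.

At $h=\eta=\chi=0$, Eq.~\eqref{eq:Z} with $M_*=M$ reads
\[
Z=M^{-k}\big(1+\lambda\bar\lambda\,\bar M\Tr G_0G_0'\big).
\]
For $k>0$, the identity $G_0-G_0'=2F_0G_0G_0'$ gives $\Tr G_0G_0'=1/(4\pi|M|^2)$. For $k=0$, the trace is $\sum_p(|\hat p+a|^2+|M|^2)^{-2}$, and its integral over $\cJ$ unfolds to an integral over $\CC$. In both cases
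\[
\int_\cJ\frac{d^2a}\pi\Tr G_0G_0'=|M|^{-2}.
\]
So $V_0(M,0)=NM^{-Nk-1}$. The integral over $|M|=t$ is $N$ when $n=Nk$, and zero otherwise.
\end{proof}

\begin{remark}
For $k>0$ the vortex moduli space is a projective bundle of dimension $Nk$ over the Jacobian, and $N$ is the top self-intersection number of its hyperplane class \cite{BDW96}. So the path integral at finite coupling equals the value that steepest descent assigns to it.
\end{remark}

\section{Some conclusions}
Theorems~\ref{th:main} and~\ref{th:qc} establish both claims of the path integral argument for a cohomological gauge theory. The integral exists as a limit of finite-dimensional ones, for all observables, and localization evaluates its topological part exactly.

The same quantum effect is behind both theorems. Matter of mass $|M|$ shifts $|\phi|^2$ by $-\frac N{2\pi}\log|M|$. In Section~\ref{sc:limit} this shift makes the measure finite. In Section~\ref{sc:qc} it allows the contour to be moved, which leaves the residue that gives $\sigma^N=q$.

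The results concern the group $U(1)$, a flat torus, and the cutoff of Eq.~\eqref{eq:def}. Flatness enters through the Fourier analysis and through the traceless matrix in Step 3 of Proposition~\ref{pr:dom}. Curved surfaces, superpotentials, non-abelian groups and the infinite-volume limit are not treated here.

\end{document}
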